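\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NU}{\mathsf{Near\text{-}Uniformity}}
\newcommand{\lt}{\mathsf{l}}
\newcommand{\an}{\mathsf{a}}
\newcommand{\ld}{\mathsf{b}}

\title{How to Trade Samples for Communication\\ When Verifying Distribution Properties}
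\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How much must an untrusted prover say to convince a verifier, who holds $s$ samples from a distribution over $N$ elements, that the distribution has high entropy? For entropy, and for all label-invariant properties, Herman and Rothblum gave a private-coin proof with $\tilde O(\sqrt N)$ samples and communication. Herman gave a public-coin proof with $\tilde O(N^{2/3})$. The best lower bound in either model has been $\Omega(\sqrt N)$.

We close this gap, and determine the whole trade-off in both models. For every $s$ between $\sqrt N\,\polylog N$ and $N/\polylog N$, the optimal communication is $\tilde\Theta(N^2/s^2)$ with public coins and $\tilde\Theta(N/s)$ with private coins. In particular, $N^{2/3}$ is the right answer for public coins, and the communication of the Herman--Rothblum protocol is optimal for its sample size. The lower bounds are unconditional and allow any number of rounds.

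Our proofs, like those of Paradise, Richardson, Bengio and Goldwasser for verifying predictive models, exchange a distribution for a sparser one satisfying the same probabilistic claims. Such a sparse distribution is the witness in our protocols, and the impostor in our lower bounds.
\end{abstract}

\section{Introduction}\label{sec:intro}

An analyst claims that a source over a million symbols is nearly uniform. An auditor worries that half of the symbols never occur. The natural check is to count repeats: two uniform samples collide with probability $10^{-6}$, and halving the support raises this to $2\cdot10^{-6}$. But the same rise occurs if a hundred symbols share one percent of the mass, and such a source \emph{is} nearly uniform. The analyst can explain which repeats are innocent, by naming the heavy symbols. How long must this explanation be? And does it help if the auditor's questions may depend on her samples?

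\subsection*{Verifying Label-Invariant Properties}

Chiesa and Gur \cite{CG18} introduced interactive proofs in which the input is a distribution $D$ over $[N]$. The Prover knows $D$, and the Verifier only has $s$ samples from it. The most studied properties in this model are the \emph{label-invariant} ones, which do not depend on the names of the elements. Bounds on the entropy and on the distance from uniform are examples. Without a Prover, these two require $\Theta(N/\log N)$ samples \cite{VV11}.

With a Prover, every label-invariant property can be verified with $\tilde O(\sqrt N)$ samples and communication \cite{HR22,HR23}. These protocols use \emph{private coins}: the Verifier sends its samples to the Prover, hidden among decoys. In a \emph{public-coin} protocol the Verifier sends only coin tosses, so its samples never leave its hands. The best such protocol, due to Herman \cite{Her24}, uses $\tilde O(N^{2/3})$ samples and communication.

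The known lower bounds are $s=\Omega(\sqrt N)$ in both models, and $c\cdot s=\tilde\Omega(N)$ for public-coin protocols with communication $c$ \cite{CG18}. Both are consistent with $c=s=\sqrt N$. The gap remained after \cite{Her24}, and is pointed out again in \cite{DDTZ26}.

\begin{description}
\item[The public-coin problem:] \emph{Does every label-invariant property have a public-coin proof with $\tilde O(\sqrt N)$ samples and communication? If not, what is the right exponent?}
\end{description}

For private coins we know of no lower bound on communication for these properties. As far as was known, $\tilde O(\sqrt N)$ samples and $\polylog N$ bits might always suffice.

\subsection*{The Lower-Bound Challenge}

Lower bounds for testing exhibit two randomly relabeled distributions whose samples look alike. A Prover breaks the symmetry on which such arguments rest. It can name the heavy elements, or describe a random slice of the domain in full, or send an arbitrary hash of $D$. The Verifier's view of $D$ after such messages has no product structure. With private coins, the messages may also respond to the very samples that the Verifier holds.

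\subsection*{The Sparser Distribution}

Paradise, Richardson, Bengio and Goldwasser \cite{PRBG26} verify that many probabilistic claims are consistent by exchanging the distribution that witnesses them for a sparse one. They fix a small support, solve a linear system for the weights, and bound the size of the solution. The sparse distribution then stands in for the original in every check that the Verifier makes.

A similar exchange works against the Verifier. Starting from a nearly uniform $D$, we delete half of its light elements and double the others. This changes the expected numbers of collisions. We restore them by solving a linear system for weights on a fixed support of $\log N$ probability values. The result $D'$ has one bit less entropy than $D$. The cheating Prover for $D'$ simply runs the honest strategy for $D$, and we show that a short conversation cannot expose the exchange.

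\subsection{Summary of Contributions}

The hard problem, $\NU$, is to accept distributions that are $o(1)$-close to uniform, and to reject those that are $o(1)$-close to uniform on half of the domain. Any protocol that verifies entropy to within $0.4$ bits, or distance from uniform to within $0.2$, solves it.

\paragraph{Public coins.} Our main result resolves the public-coin problem.

\begin{theorem*}[Theorem~\ref{thm:public}, informal]
A public-coin proof for $\NU$ with $s$ samples needs $\tilde\Omega(N^2/s^2)$ bits from the Prover. In particular, $\max\{c,s\}=\tilde\Omega(N^{2/3})$.
\end{theorem*}

\paragraph{Private coins.} The same pair of distributions gives a bound for general protocols.

\begin{theorem*}[Theorem~\ref{thm:private}, informal]
Any proof for $\NU$ with $s$ samples needs $\tilde\Omega(N/s)$ bits of communication.
\end{theorem*}

\paragraph{Matching protocols.} Both bounds are attained along the entire curve.

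\begin{theorem*}[Theorem~\ref{thm:upper}, informal]
For $\sqrt N\,\polylog N\le s\le N$ and constant proximity, every label-invariant property has an $s$-sample public-coin proof with $\tilde O(N^2/s^2)$ bits, and an $s$-sample private-coin proof with $\tilde O(N/s)$ bits.
\end{theorem*}

Thus, at every sample size, public coins square the communication.

\begin{center}
\begin{tabular}{llll}
\toprule
 & Earlier protocols $(s,c)$ & Earlier bound on $c$ & This work\\
\midrule
Public coins & $(\sqrt N,N)$ \cite{CG18}, $(N^{2/3},N^{2/3})$ \cite{Her24} & $N/s$ \cite{CG18} & $c=\tilde\Theta(N^2/s^2)$\\
Private coins & $(\sqrt N,\sqrt N)$ \cite{HR22} & none known to us & $c=\tilde\Theta(N/s)$\\
\bottomrule
\end{tabular}
\end{center}

\section{Technical overview}

We ignore logarithmic factors in this section. Let $\lambda\approx s/N$. Each element receives an independent random \emph{type}, which fixes its \emph{rate}: the expected number of times that it is sampled. Almost all elements are \emph{light}, with rate $\lambda$.

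\subsection{The lower bounds}

\emph{Anchors.} Sparsifying the light elements preserves the mean of each rate, and creates about $N\lambda^2$ extra collisions. To cancel them, we give a $\lambda$ fraction of the elements roughly constant rates. These are the \emph{anchors}. Moving a $\lambda$ fraction of the anchors to neighboring rates restores the first $\log N$ moments.

\emph{The ladder.} The Prover could defeat the anchors by naming them all within a slice of the domain. We therefore add a \emph{ladder} of types: for each $k$, a $2^{-k}$ fraction of the elements has rate $2^k\lambda$. Suppose the Verifier learns $\kappa$ bits about an element, on average. This is too little to rule out the rung with $2^{-k}\approx\kappa$. That rung produces a repeat with probability $\lambda^2/\kappa$, which masks a change of $\lambda^2$ up to $\chi^2$-divergence $\lambda^2\kappa$. If the Verifier's beliefs about different elements were independent, the total divergence would be $\lambda^2\sum_i\kappa_i\le\lambda^2c$.

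\emph{Removing independence.} Lemma~\ref{lem:advice} shows that this calculation holds for arbitrary messages. All rates are small, so the samples can be generated from the types of a random half of the elements. Given that half, the counts are independent, and Bessel's inequality applies. Meanwhile, the information that the transcript carries about individual elements of the other half sums to at most $c$.

\emph{Private coins.} Now the honest Prover and the Verifier form a two-party protocol, in which Alice holds the types and Bob holds the counts. Tabulate the elements by (type, count). The tables of $D$ and $D'$ have the same row sums, since Alice's input is unchanged. They have almost the same column sums, since the moments match. Their difference is therefore a sum of $2\times2$ swaps. Each swap can be triggered by the AND of a bit of Alice and a bit of Bob, and there is room for $1/\lambda$ copies of all the swaps. This embeds set disjointness on $1/\lambda$ elements.

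\subsection{The protocols}

Here the sparse distribution is an honest witness. The Verifier picks a public random set of about $M$ elements. After rescaling, the restriction of $D$ to this set has nearly the same histogram as $D$, apart from very heavy elements that the Verifier can learn alone. Each sample from the restriction costs $N/M$ samples from $D$. We then run a known protocol on the restriction.

\section{Related work}

\paragraph{Proofs for distributions.} Chiesa and Gur \cite{CG18} already separated private from public coins for a particular property, so the Goldwasser--Sipser transformation \cite{GS86} has no efficient analogue here. Their public-coin lower bound emulates the protocol by a tester with $O(cs)$ samples, and so cannot pass $cs=N$. Asking the Prover about a public random set of elements is also the starting point of Herman's protocol \cite{Her24}, whose bounds we recover at $M=N^{2/3}$. Other work treats general properties \cite{HR24}, computational soundness \cite{HR24b}, the Prover's sample complexity \cite{HR25,GR25}, conditional queries \cite{BBCS25} and differential privacy \cite{DDTZ26}. The opposite claim, that $D$ is \emph{far} from uniform, is much cheaper to verify \cite{CPSTY26}.

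\paragraph{Sparse witnesses and moment matching.} The exchange of a distribution for a sparser one, which also appears in \cite{PRBG26}, goes back to Carath\'eodory's theorem. We do not use their algebraic encoding. Matching moments of Poisson mixtures is the standard route to testing lower bounds \cite{RRSS09,Val11,VV11,WY16}. Hiding collisions behind heavy elements comes from the $N^{2/3}$ bound for closeness testing \cite{BFRSW13,Val11}. We need more than two priors with equal moments: we need a coupling of them that stays hidden when one side is partly revealed. This is the purpose of the ladder, and of moving anchors only slightly.

\paragraph{Information and communication.} Per-coordinate $\chi^2$ bounds are central to testing under information constraints \cite{ACT20}. There the samples are compressed, whereas here the compressed object is the distribution itself. The erasure step in Lemma~\ref{lem:advice} is related to the area theorem for extrinsic information \cite{AKB04}. Reductions from communication complexity to testing were introduced in \cite{BBM12}, and brought to distribution testing in \cite{BCG19}.

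\section{Conventions and definitions}

We write $\log$ for the base-$2$ logarithm, and measure $\KL$ and mutual information in nats. The notation $\tilde O$ hides powers of $\log N$. The Poisson law with mean $r$ is $\Poi_r$. For a function $f$ and a distribution $Q$ on $\{0,1,2,\dots\}$, let $\|f\|_Q^2=\sum_y f(y)^2/Q(y)$. Thus $\|f\|_1\le\|f\|_Q$ and $\chi^2(Q'\|Q)=\|Q'-Q\|_Q^2$.

\begin{definition}[Protocols]
The Verifier draws $s$ independent samples from a distribution $D$ over $[N]$. It exchanges messages of fixed lengths, $c$ bits in total, with a Prover who knows $D$. On a yes-instance, some Prover makes it accept with probability at least $2/3$. On a no-instance, no Prover makes it accept with probability above $1/3$. The protocol is \emph{public-coin} if the Verifier's messages are fresh random bits, so that the samples affect only the final decision. Running time and the number of rounds are unrestricted.
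\end{definition}

\begin{definition}[$\NU$]
Let $L=\lceil\log N\rceil$. A yes-instance is within total variation distance $L^{-2}$ of the uniform distribution on $[N]$. A no-instance is within $L^{-2}$ of the uniform distribution on some set of size $\lfloor N/2\rfloor$.
\end{definition}

Yes-instances have entropy $\log N-o(1)$, and no-instances have entropy $\log N-1\pm o(1)$. No-instances are also $0.3$-far from the label-invariant property of being $0.1$-close to uniform. We use the following published results.

\begin{fact}[\cite{KS92,Raz92}]\label{fact:disj}
Alice and Bob hold subsets of $[m]$ that are disjoint or share exactly one element. Deciding which, with shared randomness and error at most $0.4$, requires $\Omega(m)$ bits.
\end{fact}

\begin{fact}[\cite{BH84}]\label{fact:binpoi}
$\TV(\mathrm{Bin}(N,\pi),\Poi_{N\pi})\le\pi$.
\end{fact}

\begin{fact}[\cite{VV17}]\label{fact:identity}
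Given an explicit distribution $Q$ over $[M]$, one can distinguish $D=Q$ from $\TV(D,Q)>\delta$ with $O(\sqrt M/\delta^2)$ samples from $D$ and any constant error.
\end{fact}

\begin{fact}[\cite{HR22,HR23}]\label{fact:HR}
Every label-invariant property of distributions over $[M]$ has a private-coin protocol that accepts members and rejects distributions that are $\delta$-far from it, with any constant error, using $\sqrt M\,\poly(\log M,1/\delta)$ samples and bits.
\end{fact}

\section{A sparser distribution satisfying the same claims}\label{sec:pair}

Throughout Sections~\ref{sec:pair}--\ref{sec:private}, $N$ is large, $\sqrt N\le s\le N/\log^{17}N$, and
\[
\lambda=2s/N,\qquad p_*=\lambda L^{-4},\qquad \eta=90\lambda L^9 .
\]
Note that $N^{-1/2}\le\lambda\le L^{-16}$.

\subsection{The yes-instance}

Let $J\le L$ be the largest integer with $2^J\lambda\le1/4$. Each $i\in[N]$ independently receives a type $\theta_i$ from the following distribution $p$.
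\begin{center}
\begin{tabular}{lll}
\toprule
Type & Rate & Probability\\
\midrule
anchor $\an_j$, for $j\in[L]$ & $r_j=j^2/(4L^2)$ & $p_*$\\
rung $\ld_k$, for $k\in[J]$ & $2^k\lambda$ & $q_k=2^{-k}L^{-4}$\\
light $\lt$ & $\lambda$ & the remainder, $p_\lt\ge1-2L^{-4}$\\
\bottomrule
\end{tabular}
\end{center}
The distribution $D_\theta$ gives each element a probability proportional to its rate.

\subsection{The no-instance}

A light element will change its rate to $0$ or $2\lambda$, with equal probability. This changes the law of a random element's rate by the signed measure
\[
\Lambda=p_\lt\bigl(\tfrac12\delta_0+\tfrac12\delta_{2\lambda}-\delta_\lambda\bigr).
\]
By Taylor's theorem,
\begin{equation}\label{eq:taylor}
\bigl|\tfrac12f(0)+\tfrac12f(2\lambda)-f(\lambda)\bigr|\le\tfrac12\lambda^2\max_{[0,2\lambda]}|f''| .
\end{equation}
We now solve for weights on the anchor rates that undo this change.

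\begin{lemma}[Weights on a fixed support]\label{lem:weights}
There is a signed measure $\nu=\sum_j\nu_j\delta_{r_j}$ with $|\nu_j|\le45\lambda^2L^4$ such that $\int f\,d(\Lambda+\nu)=0$ for every polynomial $f$ of degree less than $L$. In particular, $\sum_j\nu_j=0$.
\end{lemma}

\begin{proof}
Let $B_1,\dots,B_L$ be the Lagrange basis for the nodes $r_1,\dots,r_L$, and put $\nu_j=-\int B_j\,d\Lambda$. The identity holds because $f=\sum_jf(r_j)B_j$. For the bound, write $B_j(x)=B_j(0)\prod_{k\ne j}(1-x/r_k)$, where
\[
|B_j(0)|=\prod_{k\ne j}\frac{k^2}{|k^2-j^2|}=\frac{2\,(L!)^2}{(L-j)!\,(L+j)!}\le2 .
\]
On $[0,2\lambda]\subseteq[0,r_1]$ every factor $1-x/r_k$ lies in $[0,1]$. Hence $|B_j''|\le2(\sum_k1/r_k)^2\le90L^4$ there, and \eqref{eq:taylor} finishes the proof.
\end{proof}

Let $x_j=-\sum_{k\le j}\nu_k$. Then $x_0=x_L=0$, $x_{j-1}-x_j=\nu_j$ and $|x_j|\le45\lambda^2L^5$. Given $\theta$, draw new rates independently as follows.
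\begin{itemize}
\item A light element gets rate $0$ or $2\lambda$, with probability $1/2$ each.
\item A rung keeps its rate.
\item An anchor $\an_j$ moves to $r_{j+1}$ with probability $\max\{x_j,0\}/p_*$, moves to $r_{j-1}$ with probability $\max\{-x_{j-1},0\}/p_*$, and otherwise stays.
\end{itemize}
An anchor moves with probability at most $\eta$. The law of a random element's rate changes by exactly $\Lambda+\nu$. Let $D'$ be proportional to the new rates.

Let $Y_i$ and $Y_i'$ be Poisson counts with the old and the new rate of $i$, drawn independently given the rates. For a type $a$, let $K_a$ and $K'_a$ be the laws of $Y_i$ and $Y'_i$ given $\theta_i=a$, and let $\Delta_a=K'_a-K_a$. For a distribution $P$ on types, write $PK=\sum_aP_aK_a$, and define $PK'$ and $P\Delta$ likewise. All rates are at most $1/4$, so $K_a(0)$ and $K_a'(0)$ are at least $3/4$.

\begin{lemma}\label{lem:norms}
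\begin{enumerate}
\item[(i)] $\|\Delta_\lt\|^2_{\Poi_\rho}\le\lambda^4/\rho^2$ for every $\rho\in[\lambda,1/4]$.
\item[(ii)] $\|\Delta_a\|_{K_a}\le\eta$ for every anchor $a$, and $\Delta_a=0$ for every rung $a$.
\item[(iii)] $\|p\Delta\|^2_{\Poi_{1/4}}\le N^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sum_y\Poi_r(y)\Poi_{r'}(y)/\Poi_\rho(y)=e^{(r-\rho)(r'-\rho)/\rho}$. So for a finitely supported signed measure $\xi$,
\begin{equation}\label{eq:charlier}
\Bigl\|\int\Poi_r\,d\xi(r)\Bigr\|^2_{\Poi_\rho}=\sum_{k\ge0}\frac{\bigl(\int(r-\rho)^k\,d\xi\bigr)^2}{k!\,\rho^k}.
\end{equation}

(i) On $[0,2\lambda]$ we have $|r-\rho|\le\rho$. By \eqref{eq:taylor}, the $k$th integral is at most $\frac12\lambda^2k(k-1)\rho^{k-2}$ in absolute value. The sum is therefore at most $\frac{\lambda^4}{4\rho^2}e^\rho(\rho^2+4\rho+2)\le\lambda^4/\rho^2$.

(ii) For adjacent anchor rates $r,r'$ we have $(r'-r)^2/r\le9/(4L^2)$. Hence $\|\Poi_{r'}-\Poi_r\|^2_{\Poi_r}=e^{(r'-r)^2/r}-1\le1$. Apply the triangle inequality.

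(iii) Take $\xi=\Lambda+\nu$, which is supported on $[0,1/4]$ and has total variation norm at most $3$. By Lemma~\ref{lem:weights}, the terms of \eqref{eq:charlier} with $k<L$ vanish. The others sum to at most $9\sum_{k\ge L}4^{-k}/k!\le N^{-3}$.
\end{proof}

\subsection{The cheating Prover}

Given a protocol for $\NU$ with $s$ samples, define a two-party \emph{experiment}. Alice holds $\theta$. She plays a fixed deterministic honest strategy for $D_\theta$, or an arbitrary strategy if $D_\theta$ is not a yes-instance. Bob holds a vector of counts. He lists each element as often as its count, shuffles the list, and runs the Verifier on the first $s$ entries. If the list is too short, he uses arbitrary samples and rejects at the end.

\begin{claim}\label{claim:experiment}
Bob accepts with probability at least $2/3-o(1)$ on $(\theta,Y)$, and at most $1/3+o(1)$ on $(\theta,Y')$.
\end{claim}

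\begin{proof}
The non-light elements have expected number at most $2NL^{-4}$. Their expected total rate, old or new, is at most $2\lambda NL^{-3}$. By Markov's inequality, with probability $1-o(1)$ their number is at most $NL^{-3}$ and both total rates are at most $\lambda NL^{-5/2}$. Also with probability $1-o(1)$, the number of light elements with new rate $2\lambda$ is $N/2\pm O(NL^{-3})$.

In that case the old rate vector is within $O(\lambda NL^{-5/2})$, in $\ell_1$, of the constant vector $\lambda$. The new one is equally close to $2\lambda$ times the indicator of a set of size $\lfloor N/2\rfloor$. So $D_\theta$ is a yes-instance and $D'$ is a no-instance. Both total rates exceed $1.8s$, so the list has at least $s$ entries with probability $1-o(1)$.

Given the rates and the length of the list, its entries are independent samples from $D_\theta$ or $D'$, respectively. Completeness gives the first bound. Soundness, applied to $D'$ and Alice's strategy, gives the second.
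\end{proof}

\section{Public coins}\label{sec:public}

\begin{theorem}\label{thm:public}
Let $\sqrt N\le s\le N/\log^{17}N$. In every public-coin protocol for $\NU$ with $s$ samples, the Prover sends $\Omega\bigl(N^2/(s^2\log^{19}N)\bigr)$ bits.
\end{theorem}

A Verifier may ignore samples, so the theorem has the following consequence.

\begin{corollary}
Every public-coin protocol for $\NU$ has $\max\{c,s\}=\tilde\Omega(N^{2/3})$.
\end{corollary}

We first bound the divergence for one element, under an arbitrary belief about its type. We then show that this controls the divergence for all elements together.

\subsection{One element}

\begin{lemma}\label{lem:one}
For every distribution $P$ on types,
\[
\chi^2(PK'\|PK)=O(\lambda^2L^{19})\cdot\KL(P\|p)+O(N^{-2}).
\]
\end{lemma}

\begin{proof}
Let $Q=PK$ and $h^2=\sum_a(\sqrt{P_a}-\sqrt{p_a})^2$. We have $h^2\le\KL(P\|p)$, so it suffices to bound $\|P\Delta\|_Q^2$ in terms of $h^2$. We use two observations. First, if $p_a\ge4h^2$ then $P_a\ge p_a/4$. Second, by Cauchy--Schwarz at each count $y$,
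\begin{equation}\label{eq:cs}
\Bigl\|\sum_az_a\Delta_a\Bigr\|_Q^2\le\sum_{a:\,z_a\ne0}\frac{z_a^2}{P_a}\|\Delta_a\|_{K_a}^2 .
\end{equation}

\emph{Case 1: $h^2\le p_*/4$.} Every anchor has $P_a\ge p_*/4$, and in particular $Q\ge(p_*/4)\Poi_{1/4}$. Write
\[
P\Delta=p\Delta+(P_\lt-p_\lt)\Delta_\lt+\sum_{a\text{ anchor}}(P_a-p_*)\Delta_a .
\]
We bound the three squared norms using Lemma~\ref{lem:norms}. The first is at most $4N^{-3}/p_*\le N^{-2}$. Since $(P_\lt-p_\lt)^2\le4h^2$, the second is at most $4h^2\cdot64\lambda^4/p_*=256\lambda^3L^4h^2$. By \eqref{eq:cs}, the third is at most
\[
\eta^2\sum_{a\text{ anchor}}(\sqrt{P_a}-\sqrt{p_*})^2\bigl(1+\sqrt{p_*/P_a}\bigr)^2\le9\eta^2h^2 .
\]

\emph{Case 2: $h^2>p_*/4$.} Write $P\Delta=P_\lt\Delta_\lt+\sum_{a\text{ anchor}}P_a\Delta_a$. By \eqref{eq:cs}, the squared norm of the sum over anchors is at most
\[
\eta^2\sum_{a\text{ anchor}}P_a\le\eta^2(2Lp_*+2h^2)\le10L\eta^2h^2 .
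\]
It remains to bound the light term. If $4h^2>q_1$, then \eqref{eq:cs} and Lemma~\ref{lem:norms}(i) with $\rho=\lambda$ give $\|P_\lt\Delta_\lt\|_Q^2\le\lambda^2\le8L^4\lambda^2h^2$.

Otherwise, let $k\le J$ be the largest index with $q_k\ge4h^2$. If $k<J$ then $q_k=2q_{k+1}<8h^2$. If $k=J$ then $q_k<8p_*<32h^2$. The rung $\ld_k$ has $P_{\ld_k}\ge q_k/4$, so $Q\ge(q_k/4)\Poi_{2^k\lambda}$. Hence
\[
\|\Delta_\lt\|_Q^2\le\frac4{q_k}\cdot\frac{\lambda^2}{4^k}=4\lambda^2L^8q_k\le128\lambda^2L^8h^2 .
\]
In both cases the total is $O(L\eta^2h^2+N^{-2})$, and $L\eta^2=O(\lambda^2L^{19})$.
\end{proof}

\subsection{All elements}

The next lemma uses nothing about our construction beyond its stated hypotheses.

\begin{lemma}[Arbitrary advice]\label{lem:advice}
Let $\theta_1,\dots,\theta_N$ be independent with law $p$. Suppose that $K_a(0),K'_a(0)\ge3/4$ for all $a$, and that $\chi^2(PK'\|PK)\le\alpha\KL(P\|p)+\gamma$ for all $P$. Let $\tau$ be any finite-valued random variable. Given $(\theta,\tau)$, draw $Y_i\sim K_{\theta_i}$ and $Y'_i\sim K'_{\theta_i}$ independently. Then
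\[
\TV\bigl((\tau,Y),(\tau,Y')\bigr)\le\sqrt{4\alpha I(\theta;\tau)+2\gamma N}.
\]
\end{lemma}

\begin{proof}
Fix a test $F$ with values in $[0,1]$. For $u\in[0,1]$ let $K^u=(1-u)K+uK'$. Let $\Phi(u)=\E F(\tau,X)$, where the $X_i\sim K^u_{\theta_i}$ are independent given $(\theta,\tau)$. We must bound $|\Phi(1)-\Phi(0)|$.

\emph{Erasing half of the types.} Fix $u<1$. Write $K_a^u=\frac12\delta_0+\frac12\tilde K_a$, where $\tilde K_a$ is a distribution with $\tilde K_a(0)\ge1/2$. Let $S$ be a uniformly random subset of $[N]$, independent of $(\theta,\tau)$. Generate $X$ by drawing $X_i\sim\tilde K_{\theta_i}$ for $i\in S$, and setting $X_i=0$ otherwise.

Let $W_i$ consist of the set $S\setminus\{i\}$ and the types of its elements. Let $P_i$ be the law of $\theta_i$ given $(\tau,W_i)$. Writing $X^{i\to y}$ for $X$ with $X_i$ replaced by $y$, define
\[
f_i(y)=\E\bigl[F(\tau,X^{i\to y})\bigm|\tau,W_i\bigr],\qquad g_i(y)=f_i(y)-f_i(0).
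\]
Given $(\tau,W_i)$, the counts $(X_j)_{j\ne i}$ are independent of $\theta_i$. Also $\sum_y\Delta_a(y)=0$. The product rule therefore gives
\begin{equation}\label{eq:deriv}
\Phi'(u)=\sum_i\E\sum_y\Delta_{\theta_i}(y)F(\tau,X^{i\to y})=\sum_i\E\sum_y(P_i\Delta)(y)\,g_i(y).
\end{equation}

\emph{The test has little total sensitivity.} Condition on $(\theta,\tau,S)$. The counts are then independent, and $\E[F\mid X_i]=f_i(X_i)$. By Bessel's inequality, $\sum_i\Var f_i(X_i)\le\Var F\le1/4$. For $i\in S$,
\[
\Var f_i(X_i)\ge\tilde K_{\theta_i}(0)\sum_y\tilde K_{\theta_i}(y)g_i(y)^2\ge\sum_yK^u_{\theta_i}(y)g_i(y)^2,
\]
since $\tilde K_a(y)=2K_a^u(y)$ for $y\ge1$ and $g_i(0)=0$. The event $i\in S$ has probability $1/2$ and is independent of $(\theta,\tau,W_i)$. Taking expectations,
\begin{equation}\label{eq:bessel}
\sum_i\E\sum_y(P_iK^u)(y)\,g_i(y)^2\le\tfrac12 .
\end{equation}

\emph{The advice has little total information.} Since $\theta_i$ is independent of $W_i$, we have $\E\KL(P_i\|p)=I(\theta_i;\tau\mid W_i)$. The set $S\setminus\{i\}$ is distributed as $S$ conditioned on $i\notin S$. For fixed $S$, the types outside $S$ are independent given $\theta_S$, so mutual information is superadditive over them. Hence
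\begin{equation}\label{eq:info}
\sum_i\E\KL(P_i\|p)=2\E_S\sum_{i\notin S}I(\theta_i;\tau\mid\theta_S)\le2\E_SI(\theta_{[N]\setminus S};\tau\mid\theta_S)\le2I(\theta;\tau).
\end{equation}

Apply Cauchy--Schwarz to \eqref{eq:deriv}. Using \eqref{eq:bessel}, the bound $K^u\ge(1-u)K$, and then \eqref{eq:info},
\[
\Phi'(u)^2\le\frac1{2(1-u)}\sum_i\E\chi^2(P_iK'\|P_iK)\le\frac{2\alpha I(\theta;\tau)+\gamma N}{2(1-u)} .
\]
Integrate, using $\int_0^1(1-u)^{-1/2}du=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:public}]
Let $\tau$ be the transcript of the experiment, and let $c$ bound the number of bits that the Prover sends. The transcript is a function of $\theta$ and the public coins, which are independent of $\theta$ and of the counts. Given these coins it takes at most $2^c$ values, so $I(\theta;\tau)\le c\ln2$. Bob's decision depends only on $\tau$, his counts and fresh randomness. By Claim~\ref{claim:experiment} and Lemmas~\ref{lem:one} and~\ref{lem:advice},
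\[
\bigl(\tfrac13-o(1)\bigr)^2\le O(\lambda^2L^{19}c)+O(1/N).
\]
Substitute $\lambda=2s/N$.
\end{proof}

\section{Private coins}\label{sec:private}

\begin{theorem}\label{thm:private}
Let $\sqrt N\le s\le N/\log^{17}N$. Every protocol for $\NU$ with $s$ samples has communication $\Omega\bigl(N/(s\log^{13}N)\bigr)$.
\end{theorem}

Throughout this section, let $\beta=4L\eta$, so that $\beta\le360L^{-6}$.

\subsection{Tables and swaps}

A \emph{cell} is a pair $(a,y)$ of a type and a count. The \emph{table} of an input $(\theta,Y)$ records how many elements fall in each cell. Given its table, either of $(\theta,Y)$ and $(\theta,Y')$ is a uniformly random arrangement. The expected tables are $\mu_{a,y}=Np_aK_a(y)$ and $\mu'_{a,y}=Np_aK'_a(y)$. Let $d=\mu'-\mu$.

In both cases an element falls outside the cell $(\lt,0)$ with probability $o(1)$. Apply Fact~\ref{fact:binpoi} to the number of such elements. It follows that, up to $o(1)$ in total variation, the entries other than $(\lt,0)$ are independent Poisson variables with means $\mu$ or $\mu'$, respectively. The entry $(\lt,0)$ is whatever makes the total $N$.

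Let $*$ denote the anchor $\an_L$, which has rate $1/4$. For each $g=(a,y)$ with $a\ne*$, $1\le y\le L$ and $d_g\ne0$, define a \emph{swap} $v_g$ and its weight $w_g$ by
\[
v_g=\operatorname{sign}(d_g)\,\bigl(e_{a,y}-e_{a,0}-e_{*,y}+e_{*,0}\bigr),\qquad w_g=|d_g| ,
\]
where the $e$'s are unit vectors. The \emph{load} of a cell is the total weight of the swaps that involve it. Call the cell $g$ \emph{fed} if it indexes a swap and $d_g>0$. A fed cell is involved in no swap but its own.

\begin{lemma}\label{lem:swaps}
We have $\|d-\sum_gw_gv_g\|_1=o(1)$. Every cell $z$ that is not fed has load at most $\beta\mu_z$.
\end{lemma}

\begin{proof}
The rows of $d$ sum to zero. Its column sums form the vector $N\cdot p\Delta$, whose $\ell_1$ norm is at most $N^{-1/2}$ by Lemma~\ref{lem:norms}(iii). Its entries with $y>L$ have total absolute value at most $2N4^{-L}\le2/N$. The table $\sum_gw_gv_g$ has zero row and column sums, vanishes for $y>L$, and agrees with $d$ when $a\ne*$ and $1\le y\le L$. These conditions determine its remaining entries, which gives the first claim.

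For the loads, note that $\Poi_r(y)\le e^{1/4}\Poi_{1/4}(y)$ for $r\le1/4$. So an anchor $a$ has
\[
K'_a\ge(1-\eta)K_a,\qquad |\Delta_a(y)|\le2\eta\,\Poi_{1/4}(y).
\]
For the light type, $K'_\lt(y)/K_\lt(y)=2^{y-1}e^{-\lambda}$ when $y\ge1$. So $-\lambda K_\lt(1)\le\Delta_\lt(1)\le0$, and $0<\Delta_\lt(y)\le(2\lambda)^y/(2\,y!)$ for $y\ge2$. In particular, $|\Delta_\lt(y)|\le42\lambda^2\Poi_{1/4}(y)$ for all $y\ge1$. We now go through the cells that have positive load and are not fed.
\begin{itemize}
\item A cell $(a,y)$ with $a\ne*$, $y\ge1$ and $d_{a,y}<0$ has load $|d_{a,y}|\le\eta\mu_{a,y}$.
\item A cell $(*,y)$ with $y\ge1$ has load at most $N(2L\eta p_*+42\lambda^2)\Poi_{1/4}(y)\le3L\eta\mu_{*,y}$.
\item Summing the previous bound over $y$, the cell $(*,0)$ has load at most $3L\eta Np_*\le4L\eta\mu_{*,0}$.
\item A cell $(a,0)$, for an anchor $a\ne*$, has load at most $2\eta Np_*\le3\eta\mu_{a,0}$.
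\item The cell $(\lt,0)$ has load at most $42\lambda^2N\le\beta\mu_{\lt,0}$.\qedhere
\end{itemize}
\end{proof}

We also need that a small shift of a Poisson variable looks like a change in its mean.

\begin{lemma}\label{lem:shift}
Let $\omega>0$, and let $X$ be an integer random variable with $\E|X|\le\beta\omega$ and $\Var X\le\beta\omega$. Then
\[
\E_{x\sim X}\TV\bigl(\Poi_\omega+x,\ \Poi_{\omega+\E X}\bigr)=O(\sqrt\beta).
\]
\end{lemma}

\begin{proof}
Let $a>0$, let $t\ge0$ be an integer, and let $Z\sim\Poi_a$. Then
\[
\KL(\Poi_a+t\,\|\,\Poi_{a+t})=t+\sum_{j=1}^t\E\ln(Z+j)-a\ln(1+t/a)-t\ln(a+t).
\]
By Jensen's inequality, the sum over $j$ is at most $\sum_{j=1}^t\ln(a+j)\le\int_a^{a+t}\ln z\,dz+\ln(1+t/a)$. So the divergence is at most $\ln(1+t/a)\le t/a$.

Suppose $|x|\le\omega/2$. Pinsker's inequality, with $a=\min\{\omega,\omega+x\}$ and $t=|x|$, gives $\TV(\Poi_\omega+x,\Poi_{\omega+x})\le\sqrt{|x|/\omega}$. The Hellinger bound $\TV(\Poi_a,\Poi_b)\le|\sqrt a-\sqrt b|$ gives $\TV(\Poi_{\omega+x},\Poi_{\omega+\E X})\le|x-\E X|/\sqrt\omega$. Each of these has expectation at most $\sqrt\beta$. Finally, $\Pr[|X|>\omega/2]\le2\beta$.
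\end{proof}

\subsection{Reduction from disjointness}

Every swap has the form $v=e_{a,y}+e_{b,0}-e_{a,0}-e_{b,y}$ for two types $a\ne b$ and some $y\ge1$. Its \emph{gadget} consists of three elements, whose types are set by a bit of Alice and whose counts are set by a bit of Bob:
\begin{center}
\begin{tabular}{lcc}
\toprule
 & bit $0$ & bit $1$\\
\midrule
Alice's types & $(a,b,b)$ & $(b,a,b)$\\
Bob's counts & $(0,0,y)$ & $(0,y,0)$\\
\bottomrule
\end{tabular}
\end{center}
Unless both bits are $1$, the three elements occupy the cells $(a,0)$, $(b,0)$ and $(b,y)$. We say that the gadget \emph{uses} these cells. If both bits are $1$, they occupy $(b,0)$, $(a,y)$ and $(b,0)$, so the table changes by exactly $v$. No gadget uses a fed cell.

\begin{proof}[Proof of Theorem~\ref{thm:private}]
Let $m=\lfloor1/(\beta L^3)\rfloor=\Omega(1/(\lambda L^{13}))$. Alice and Bob hold subsets of $[m]$ as in Fact~\ref{fact:disj}. Using shared randomness, they do the following.
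\begin{enumerate}
\item Draw a table $Z$ with independent entries $Z_z\sim\Poi_{\mu_z}$ for $z\ne(\lt,0)$, and complete it to total $N$. Independently, draw $k_g\sim\Poi_{w_g}$ for every swap $g$.
\item For each $i\in[m]$ and each $g$, set aside $k_g$ gadgets for $v_g$, taking from $Z$ the elements that they use. Abort if some entry of $Z$ is too small.
\item In the gadgets of index $i$, each player's bit says whether $i$ is in that player's set. All other elements keep the type and count of their cell.
\item Relabel the $N$ elements by a uniformly random permutation, and run the experiment of Claim~\ref{claim:experiment}.
\end{enumerate}
Alice knows all the types and Bob knows all the counts, so only the last step needs communication. There are $O(L^2)$ cells with positive load.

\emph{Aborting is rare.} Let $U$ be the number of elements taken from a cell $z$ that is not fed. By Lemma~\ref{lem:swaps}, $\E U\le m\beta\mu_z\le\mu_z/L^3$, so $\Pr[U>\mu_z/2]\le2/L^3$. For $z\ne(\lt,0)$, independence and Chebyshev's inequality give
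\[
\Pr[U>0\text{ and }Z_z<\mu_z/2]\le\beta\mu_z\cdot4/\mu_z=4\beta .
\]
Also $Z_{\lt,0}\ge N/2$ with probability $1-o(1)$. By a union bound, the players abort with probability $o(1)$.

\emph{Disjoint sets.} The final table is $Z$. So the input to the experiment is $o(1)$-close to $(\theta,Y)$.

\emph{One common element.} The final table is $Z+\sum_gk_gv_g$. Consider a cell $z\ne(\lt,0)$ that has positive load and is not fed. Its shift $\sum_gk_gv_g(z)$ has expected absolute value and variance at most its load, hence at most $\beta\mu_z$. Condition on all the $k_g$, and replace the entry of each such cell by a fresh Poisson variable whose mean is the entry's unconditional mean. By Lemma~\ref{lem:shift}, this costs $O(L^2\sqrt\beta)=o(1)$ in total variation, on average over the $k_g$.

The entry of a fed cell $g$ is $Z_g+k_g$, which is exactly Poisson. So after the replacement, the entries other than $(\lt,0)$ are independent Poisson variables with means $\mu+\sum_gw_gv_g$. By Lemma~\ref{lem:swaps}, these means are within $o(1)$ of $\mu'$ in $\ell_1$, and $\TV(\Poi_a,\Poi_b)\le|a-b|$. So the input to the experiment is $o(1)$-close to $(\theta,Y')$.

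By Claim~\ref{claim:experiment}, the players decide disjointness with error $1/3+o(1)$. Fact~\ref{fact:disj} gives $c=\Omega(m)$.
\end{proof}

\section{Matching protocols from a sparse witness}\label{sec:upper}

\begin{theorem}\label{thm:upper}
Let $\Pi$ be a label-invariant property, let $0\le\eps_1<\eps_2\le1$, and let $1\le M\le N$. The following protocols accept distributions that are $\eps_1$-close to $\Pi$ and reject those that are $\eps_2$-far. All bounds hide a factor $\poly(\log N,1/(\eps_2-\eps_1))$.
\begin{itemize}
\item A two-message public-coin protocol with $N/\sqrt M$ samples and $M$ bits.
\item A private-coin protocol with $N/\sqrt M$ samples and $\sqrt M$ bits.
\end{itemize}
\end{theorem}

Taking $M=(N/s)^2\,\polylog N$ matches Theorems~\ref{thm:public} and~\ref{thm:private}.

\subsection{Profiles}

The \emph{profile} of $D$ is the function $n_D(t)=|\{x:D(x)>t\}|$ on $t>0$. It is nonincreasing, has integral $1$, and satisfies $n_D(t)\le1/t$. For two distributions $D$ and $Q$, the distance $\|D-Q\|_1$ is the integral over $t$ of the size of the symmetric difference of $\{D>t\}$ and $\{Q>t\}$. This is at least $\|n_D-n_Q\|_1$, with equality if $D$ and $Q$ are sorted in the same order. Hence
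\begin{equation}\label{eq:profile}
\inf_{Q\in\Pi}\TV(D,Q)=\inf_{Q\in\Pi}\tfrac12\|n_D-n_Q\|_1 .
\end{equation}

In a \emph{$\delta$-profile protocol} the Verifier either rejects or outputs a function. With the honest Prover, it rejects with probability at most $0.02$. With any Prover, it outputs a function more than $\delta$ away from $n_D$ in $L^1$ with probability at most $0.02$.

\begin{lemma}\label{lem:base}
On a domain of size $O(M)$ there are $\delta$-profile protocols with $s_0=\sqrt M\,\poly(\log N,1/\delta)$ samples, of two kinds. One consists of a single Prover message of $M\,\poly(\log N,1/\delta)$ bits. The other uses private coins and $\sqrt M\,\poly(\log N,1/\delta)$ bits.
\end{lemma}

\begin{proof}
The first is the protocol of \cite{CG18}. The Prover sends a distribution $Q$ within total variation distance $1/(100s_0)$ of $D$. The Verifier runs the test of Fact~\ref{fact:identity} at distance $\delta/2$, and outputs $n_Q$ if it passes.

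For the second, let $M'$ be the domain size and $\delta'=\delta/4$. The Prover rounds each probability down to the grid $\{0\}\cup\{(\delta'/M')(1+\delta')^j:j\ge0\}$. It sends the profile $\tilde n$ of the rounded vector, which takes $\poly(\log N,1/\delta)$ bits and satisfies $\|\tilde n-n_D\|_1\le2\delta'$. The parties apply Fact~\ref{fact:HR} at distance $\delta'$ to the label-invariant property $\{Q:\|n_Q-\tilde n\|_1\le2\delta'\}$. The Verifier outputs $\tilde n$ if this accepts.
\end{proof}

\subsection{The full protocol and analysis}

Let $\delta=(\eps_2-\eps_1)/1000$. Let $B$ be the power of two with $N/M\le B<2N/M$, and put $\varphi=1/B$ and $t_0=\delta^2\varphi$.

\begin{enumerate}
\item The Verifier sends $O(\log N)$ random bits describing a pairwise independent hash function from $[N]$ to $[B]$. Let $T$ be the preimage of $1$. The Verifier rejects if $|T|>100M$.
\item Let $Z=D(T)+\varphi$. The \emph{sparse witness} $\tilde D$ is the distribution on $T\cup\{\bot\}$ with $\tilde D(x)=D(x)/Z$ and $\tilde D(\bot)=\varphi/Z$. The parties run a protocol of Lemma~\ref{lem:base} on $\tilde D$. The Verifier rejects or obtains $\tilde n$.
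\item The Verifier forms the empirical distribution $\hat D$ of $s_1=\lceil1/(\varphi\delta^4)\rceil$ fresh samples, and sets $\hat Z=\hat D(T)+\varphi$. It defines
\[
\hat n(t)=\begin{cases}\tilde n(t/\hat Z)/\varphi&\text{if }t<t_0,\\ n_{\hat D}(t)&\text{if }t\ge t_0.\end{cases}
\]
\item The Verifier accepts if and only if $\inf_{Q\in\Pi}\frac12\|\hat n-n_Q\|_1\le(\eps_1+\eps_2)/2$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
To sample from $\tilde D$, the Verifier repeats the following trial until it produces an output. With probability $1/2$, it draws $x\sim D$ and outputs $x$ if $x\in T$. Otherwise, it outputs $\bot$ with probability $\varphi$. A trial succeeds with probability $Z/2\ge\varphi/2$. So $200s_0/\varphi$ trials suffice with probability $0.99$, and the Verifier rejects if they do not. The sample and communication bounds follow. With the first protocol of Lemma~\ref{lem:base}, the samples affect only the final decision.

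\emph{The random set.} Let $n_T(t)=|\{x\in T:D(x)>t\}|$. By pairwise independence,
\[
\E\bigl|n_T(t)/\varphi-n_D(t)\bigr|\le\sqrt{n_D(t)/\varphi}\le1/\sqrt{t\varphi},
\]
whose integral over $(0,t_0)$ is $2\delta$. By Markov's inequality, with probability $0.97$,
\begin{equation}\label{eq:goodT}
|T|\le100M,\qquad D(T)\le100\varphi,\qquad\int_0^{t_0}|n_T/\varphi-n_D|\le200\delta .
\end{equation}
Given this, Chebyshev's inequality gives $|\hat Z-Z|\le100\delta^2\varphi$ with probability $0.99$, and then $\hat Z\le201\varphi$.

\emph{Small probabilities.} Suppose $\|\tilde n-n_{\tilde D}\|_1\le\delta$. Then $\int|\tilde n(t/\hat Z)-n_{\tilde D}(t/\hat Z)|\,dt\le\delta\hat Z$. By monotonicity, $\int|n_{\tilde D}(t/\hat Z)-n_{\tilde D}(t/Z)|\,dt=|\hat Z-Z|$. For $t<t_0$ we have $n_{\tilde D}(t/Z)=n_T(t)+1$. Together with \eqref{eq:goodT},
\[
\int_0^{t_0}|\hat n-n_D|\le201\delta+100\delta^2+\delta^2+200\delta\le502\delta .
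\]

\emph{Large probabilities.} We have
\[
\int_{t_0}^\infty|n_{\hat D}-n_D|\le\sum_x\bigl|\max\{\hat D(x),t_0\}-\max\{D(x),t_0\}\bigr| .
\]
If $D(x)\ge t_0/2$, the term for $x$ has expectation at most $\sqrt{D(x)/s_1}\le D(x)\sqrt{2/(t_0s_1)}$. Otherwise the term is at most $(\hat D(x)-D(x))^2/(2t_0)$, with expectation at most $D(x)/(2t_0s_1)$. Since $t_0s_1\ge\delta^{-2}$, the sum has expectation at most $2\delta$. It is at most $200\delta$ with probability $0.99$.

So for any Prover, with probability at least $0.9$, the Verifier either rejects before the last step or has $\|\hat n-n_D\|_1\le702\delta$. With the honest Prover, the second alternative holds with probability at least $0.9$. In that case \eqref{eq:profile} shows that the last step estimates the distance from $D$ to $\Pi$ to within $351\delta<(\eps_2-\eps_1)/2$, and so decides correctly.
\end{proof}

\section{Conclusions and open problems}

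At constant proximity, the worst-case cost of verifying a label-invariant property is now known up to logarithmic factors: $cs=\tilde\Theta(N)$ with private coins, and $cs^2=\tilde\Theta(N^2)$ with public coins. One pair of distributions gives both lower bounds, and one sparse witness gives both protocols.

\paragraph{Sharper bounds.} We have not optimized the powers of $\log N$. We also do not determine the optimal dependence on the proximity parameter.

\paragraph{A single message.} Theorem~\ref{thm:public} applies to non-interactive proofs, but our protocol needs the Verifier to speak first. Does a non-interactive proof of $\NU$ need either $\tilde\Omega(N)$ bits or $\tilde\Omega(N)$ samples?

\paragraph{Between the two models.} The proof of Theorem~\ref{thm:public} needs only that the Verifier's messages are independent of its samples. It would be interesting to know how the communication falls from $N^2/s^2$ to $N/s$ when these messages may reveal a limited amount about the samples, as in differentially private verification \cite{DDTZ26}.

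\begin{thebibliography}{BFRSW13}
\small
\bibitem[ACT20]{ACT20} J. Acharya, C. Canonne and H. Tyagi. Inference under information constraints I: Lower bounds from chi-square contraction. \emph{IEEE Trans. Inf. Theory}, 2020.
\bibitem[AKB04]{AKB04} A. Ashikhmin, G. Kramer and S. ten Brink. Extrinsic information transfer functions: Model and erasure channel properties. \emph{IEEE Trans. Inf. Theory}, 2004.
\bibitem[BBCS25]{BBCS25} A. Biswas, M. Bun, C. Canonne and S. Sivakumar. Interactive proofs for distribution testing with conditional oracles. ECCC TR25-198, 2025.
\bibitem[BBM12]{BBM12} E. Blais, J. Brody and K. Matulef. Property testing lower bounds via communication complexity. \emph{Computational Complexity}, 2012.
\bibitem[BCG19]{BCG19} E. Blais, C. Canonne and T. Gur. Distribution testing lower bounds via reductions from communication complexity. \emph{ACM Trans. Comput. Theory}, 2019.
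\bibitem[BFRSW13]{BFRSW13} T. Batu, L. Fortnow, R. Rubinfeld, W. Smith and P. White. Testing closeness of discrete distributions. \emph{J. ACM}, 2013.
\bibitem[BH84]{BH84} A. Barbour and P. Hall. On the rate of Poisson convergence. \emph{Math. Proc. Cambridge Philos. Soc.}, 1984.
\bibitem[CG18]{CG18} A. Chiesa and T. Gur. Proofs of proximity for distribution testing. \emph{ITCS}, 2018.
\bibitem[CPSTY26]{CPSTY26} C. Canonne, S. Polgar, A. Singh, A. Thyagarajan and Q. Yang. Verification of statistical properties: Redefining the possible. arXiv:2611.26951, 2026.
\bibitem[DDTZ26]{DDTZ26} E. Du, C. Dwork, P. Tankala and L. Zhang. Differentially private verification of distribution properties. arXiv:2604.10819, 2026.
\bibitem[GR25]{GR25} O. Goldreich and G. Rothblum. On doubly-sublinear interactive proofs for distributions. ECCC TR25-200, 2025.
\bibitem[GS86]{GS86} S. Goldwasser and M. Sipser. Private coins versus public coins in interactive proof systems. \emph{STOC}, 1986.
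\bibitem[Her24]{Her24} T. Herman. Public coin interactive proofs for label-invariant distribution properties. \emph{RANDOM}, 2024.
\bibitem[HR22]{HR22} T. Herman and G. Rothblum. Verifying the unseen: Interactive proofs for label-invariant distribution properties. \emph{STOC}, 2022.
\bibitem[HR23]{HR23} T. Herman and G. Rothblum. Doubly-efficient interactive proofs for distribution properties. \emph{FOCS}, 2023.
\bibitem[HR24a]{HR24} T. Herman and G. Rothblum. Interactive proofs for general distribution properties. \emph{FOCS}, 2024.
\bibitem[HR24b]{HR24b} T. Herman and G. Rothblum. How to verify any (reasonable) distribution property: Computationally sound argument systems for distributions. arXiv:2409.06594, 2024.
\bibitem[HR25]{HR25} T. Herman and G. Rothblum. Proving natural distribution properties is harder than testing them. ECCC TR25-152, 2025.
\bibitem[KS92]{KS92} B. Kalyanasundaram and G. Schnitger. The probabilistic communication complexity of set intersection. \emph{SIAM J. Discrete Math.}, 1992.
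\bibitem[PRBG26]{PRBG26} O. Paradise, O. Richardson, Y. Bengio and S. Goldwasser. How to verify probabilistic consistency of predictive models. arXiv, August 2026.
\bibitem[Raz92]{Raz92} A. Razborov. On the distributional complexity of disjointness. \emph{Theoret. Comput. Sci.}, 1992.
\bibitem[RRSS09]{RRSS09} S. Raskhodnikova, D. Ron, A. Shpilka and A. Smith. Strong lower bounds for approximating distribution support size and the distinct elements problem. \emph{SIAM J. Comput.}, 2009.
\bibitem[Val11]{Val11} P. Valiant. Testing symmetric properties of distributions. \emph{SIAM J. Comput.}, 2011.
\bibitem[VV11]{VV11} G. Valiant and P. Valiant. Estimating the unseen: An $n/\log(n)$-sample estimator for entropy and support size, shown optimal via new CLTs. \emph{STOC}, 2011.
\bibitem[VV17]{VV17} G. Valiant and P. Valiant. An automatic inequality prover and instance optimal identity testing. \emph{SIAM J. Comput.}, 2017.
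\bibitem[WY16]{WY16} Y. Wu and P. Yang. Minimax rates of entropy estimation on large alphabets via best polynomial approximation. \emph{IEEE Trans. Inf. Theory}, 2016.
\end{thebibliography}

\end{document}
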